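\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}

\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ang}{\nabla_{\!\perp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Many-body operators with inverse-square interactions]{Strichartz estimates for\\many-body Schr\"odinger operators\\with large inverse-square interactions}
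\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global-in-time Strichartz estimates, including the endpoint, for any number of quantum particles in dimension $d\geq3$ whose interactions are bounded by a multiple of the inverse-square potential. No smallness, smoothness, symmetry, or monotonicity is assumed. The only further hypothesis is that the Hamiltonian obeys a Hardy inequality, which is automatic for non-negative interactions.

The main step is a resolvent estimate, uniform in the energy, whose weight is the reciprocal of the distance to the collision set. This estimate holds in every dimension and is equivalent to the Hardy inequality.
\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{100mm}
{\small {\bf Key Words:} Many-body Schr\"odinger operator; inverse-square potential; Strichartz estimates; Kato smoothing; Hardy inequality.}\\
{\small {\bf AMS Classification:} 35Q41, 35P25, 81U10.}
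\end{minipage}
\end{center}

\section{Introduction}

This paper concerns the dispersive properties of the Hamiltonian
\begin{equation}\label{Nbody}
-\sum_{j=1}^N \tfrac1{2m_j}\Delta_{x_j}+\sum_{i<j}V_{ij}(x_i-x_j) \qtq{with} |V_{ij}(y)|\lesssim |y|^{-2},
\end{equation}
which describes $N$ particles in $\R^d$ with masses $m_j>0$. When $N=2$ and the interaction is a multiple of $|y|^{-2}$, removing the center of mass leads to the operator $\mathcal L_a=-\Delta+a|x|^{-2}$.

It is convenient to use the geometric description of such systems. Let $X$ be a Euclidean space of dimension $n$ and let $\{X^b\}_{b\in\B}$ be a finite non-empty family of non-zero subspaces. We write $x^b$ for the orthogonal projection of $x$ onto $X^b$, and $X_b$ for the orthogonal complement of $X^b$. The collision set and the distance to it are
$$
\Sigma:=\bigcup_{b\in\B}X_b \qtq{and} \rho(x):=\dist(x,\Sigma)=\min_{b\in\B}|x^b|.
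$$
We study
\begin{equation}\label{H1}
H=-\Delta+V,\qquad V(x)=\sum_{b\in\B}V_b(x^b),\qquad |V_b(y)|\leq\Lambda|y|^{-2},
\end{equation}
where the $V_b$ are real and measurable and $\Lambda$ is arbitrarily large. A linear change of variables puts \eqref{Nbody} in this form with $\dim X^b=d$, whether or not the center of mass is removed. External potentials and interactions among three or more particles are also allowed. We assume that $H$ obeys a Hardy inequality: for some $\delta>0$,
\begin{equation}\label{H2}
\fq(u):=\int_X|\nabla u|^2+V|u|^2\,dx\geq\delta\int_X\frac{|u|^2}{\rho^2}\,dx \qtq{for all} u\in C_c^\infty(X\setminus\Sigma).
\end{equation}
We take $H$ to be the Friedrichs extension; see subsection~\ref{SS:H}.

When all $\dim X^b\geq3$, condition \eqref{H2} says precisely that $-\Delta+(1+\eta)V\geq0$ for some $\eta>0$. In particular, it holds whenever $V\geq0$. By the many-particle Hardy inequality of \cite{HHLT}, it also holds for \eqref{Nbody} when $d\geq 3$, $m_j=\frac12$, and $V_{ij}(y)\geq a|y|^{-2}$ with $a>-(d-2)^2/N$. In dimensions one and two, it holds if $V_{ij}(y)\geq a|y|^{-2}$ with $a>0$.

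Our starting point is the work of Killip, Miao, Visan, Zhang, and Zheng \cite{KMVZZ}, who compared the Sobolev spaces of $\mathcal L_a$ with those of $-\Delta$. Their aim was to treat scaling-critical dispersive equations whose linear part is not a small perturbation of the Laplacian. In applications such as \cite{KMVZZ:NLS,Liu}, their harmonic analysis is used together with the global Strichartz estimates for $\mathcal L_a$ of Burq, Planchon, Stalker, and Tahvildar-Zadeh \cite{BPST1}. For three or more particles, the serious obstacle is this second ingredient. The potential is then singular along unbounded subspaces and does not decay at infinity, and particles may collide repeatedly. We overcome these difficulties by proving the following estimate.

\begin{theorem}[Uniform resolvent estimate]\label{T:res}
Assume \eqref{H1} and \eqref{H2}. Then
\begin{equation}\label{res}
\big\|\rho^{-1}(H-z)^{-1}\rho^{-1}\big\|_{L^2\to L^2}\leq C \qtq{for all} z\in\C\setminus[0,\infty),
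\end{equation}
where $C$ depends only on $\Lambda$, $\delta$, and the subspaces $X^b$.
\end{theorem}

Conversely, \eqref{res} implies \eqref{H2}; see Proposition~\ref{P:nec}.

In the two-body case $\rho(x)=|x|$, this estimate is due to Kato and Yajima \cite{KY} when $V=0$. For $\mathcal L_a$, and for potentials of critical decay obeying a further condition on their radial derivative, see \cite{BPST1,BPST2,BM}.

For general $N$, Iorio and O'Carroll \cite{IO} proved uniform resolvent bounds with weights $|V_{ij}|^{1/2}$ when the interactions are small in $L^{d/2-\eps}\cap L^{d/2+\eps}$. Lavine \cite{Lav1,Lav2} obtained smoothing estimates for repulsive forces, with more rapidly decaying weights. For three and four particles and potentials decaying faster than $|y|^{-2}$, equations of Faddeev type give weighted bounds outside an exceptional set of energies \cite{GM,Hag}. The general theory of many-body scattering \cite{PSS,SS,Graf,Yaf1} needs neither smallness nor repulsivity, and it allows bound states. However, its limiting absorption principle holds away from thresholds and uses weights that decay in every direction of $X$. Such weights do not dominate $|V|^{1/2}$. The weight in \eqref{res} does, and this is what leads to Strichartz estimates.

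We call $(Y,q,p)$ \emph{admissible} if $Y\subseteq X$ is a subspace of dimension $m\geq1$ and
$$
\tfrac2q+\tfrac mp=\tfrac m2,\qquad 2\leq q\leq\infty,\qquad 2\leq p<\infty.
$$
The associated norm is that of $L^q_tL^p_YL^2_{Y^\perp}:=L^q(\R;L^p(Y;L^2(Y^\perp)))$. Taking $Y=X$ gives the usual Strichartz norms. Taking $Y=X^b$ measures the dispersion of the relative position of one pair of particles. Our main result covers all such norms.

\begin{theorem}[Strichartz estimates]\label{T:str}
Assume \eqref{H1}, \eqref{H2}, and $\dim X^b\geq3$ for all $b\in\B$. Then for every admissible $(Y,q,p)$,
\begin{equation}\label{hom}
\big\|e^{-itH}f\big\|_{L^q_tL^p_YL^2_{Y^\perp}}\lesssim\|f\|_{L^2}.
\end{equation}
If $(\tilde Y,\tilde q,\tilde p)$ is also admissible, and either $\tilde Y=Y$ or $(q,\tilde q)\neq(2,2)$, then
\begin{equation}\label{inhom}
\Big\|\int_{-\infty}^te^{-i(t-s)H}F(s)\,ds\Big\|_{L^q_tL^p_YL^2_{Y^\perp}}\lesssim\|F\|_{L^{\tilde q'}_tL^{\tilde p'}_{\tilde Y}L^2_{\tilde Y^\perp}}.
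\end{equation}
The constants depend on the potentials only through $\Lambda$ and $\delta$. Moreover, $e^{itH}e^{it\Delta}$ converges strongly to a unitary operator as $t\to+\infty$ and as $t\to-\infty$.
\end{theorem}

The closest earlier result is due to Hong \cite{Hong}, who proved Strichartz estimates in such mixed norms for interactions that are small in $L^{d/2,\infty}$. Related two-body estimates are used in the study of the Hartree--Fock--Bogoliubov equations \cite{CGMZ}. Removing the smallness assumption is posed as a problem, in the setting of waveguides, in \cite[\S5]{Zhao}. To our knowledge, \eqref{hom} was not known for $N\geq3$ even for general non-negative $V_{ij}\in C_c^\infty(\R^3)$. For such potentials, our constants are also uniform under the Gross--Pitaevskii rescaling $V_{ij}\mapsto\lambda^2V_{ij}(\lambda\,\cdot)$, with the number of particles fixed.

The case omitted from \eqref{inhom} can fail already when $V=0$; see \cite{DM}. Hypothesis \eqref{H2} cannot be weakened to $H\geq0$, because the endpoint estimate fails for $\mathcal L_a$ at the critical coupling \cite{Miz}. Our constants come from a compactness argument, so we obtain no information on their growth with $N$.

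Nonlinear problems call for estimates with Euclidean derivatives, which was the purpose of \cite{KMVZZ}. For non-negative interactions these follow readily.

\begin{corollary}\label{C:sob}
Assume \eqref{H1}, $V\geq0$, and $d:=\min_b\dim X^b\geq3$. If $(X,q,p)$ is admissible, $0<s\leq1$, and $sp<d$, then
$$
\big\|(-\Delta)^{\frac s2}e^{-itH}f\big\|_{L^q_tL^p_x}\lesssim\big\|(-\Delta)^{\frac s2}f\big\|_{L^2} \qtq{for all} f\in H^1(X).
$$
\end{corollary}

The proof of Theorem~\ref{T:res} follows a principle stressed in \cite{KMVZZ}: limiting problems should be understood first. Our hypotheses are dilation invariant, so it suffices to work at energy one, uniformly in the potential. Far away in a direction $\om$, the operator $H$ is close to an operator $H_\om$ that commutes with translations along $\om$. We may assume the theorem for $H_\om$ by induction on $n$.

To pass from $H_\om$ to $H$ we must localize to a cone about $\om$, and a plain cutoff loses a logarithm. We avoid this loss in two ways. When the momentum along $\om$ is not small, we localize with a first-order operator whose commutator with $\Delta$ contains only angular derivatives. This idea comes from Yafaev's work on asymptotic completeness \cite{Yaf1,Yaf2}, which builds on \cite{DS,SS,Graf}. When that momentum is small, the wave moves across the cone, and its angular derivative controls the wave itself. In both cases a Morawetz inequality bounds the angular derivatives. All our vector fields are tangent to the collision planes, and so we never need to differentiate $V$. What remains is a compact error, which we remove as in \cite{Agmon} by excluding positive eigenvalues. For this last step we adapt the method of Froese and Herbst \cite{FH}.

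The rest of this section discusses the definition of $H$ and fixes notation. Section~\ref{S:energy} reduces Theorem~\ref{T:res} to unit energy. Section~\ref{S:mor} contains the Morawetz inequality, and Section~\ref{S:sub} the comparison with the operators $H_\om$. In Section~\ref{S:eig} we exclude positive eigenvalues and finish the proof of Theorem~\ref{T:res}. Theorem~\ref{T:str} and Corollary~\ref{C:sob} are proved in Section~\ref{S:str}.

\subsection{The operator $H$ and the Hardy inequality.}\label{SS:H}
Let $Q:=\{u\in H^1(X):\rho^{-1}u\in L^2\}$, with its natural norm. The space $C_c^\infty(X\setminus\Sigma)$ is dense in $Q$. Indeed, one can cut out the set $\{\rho\leq\eps\}$ using a function whose gradient is $O(\rho^{-1}1_{\rho\leq2\eps})$, and then truncate and mollify. As $|V|\lesssim\rho^{-2}$, hypothesis \eqref{H2} gives
\begin{equation}\label{coer}
\fq(u)\sim\|\nabla u\|_{L^2}^2+\|\rho^{-1}u\|_{L^2}^2 .
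\end{equation}
Thus the Friedrichs extension has form domain $Q$. Its domain $D(H)$ consists of those $u\in Q$ for which $-\Delta u+Vu$, taken in the sense of distributions on $X\setminus\Sigma$, belongs to $L^2$. The resolvent maps $Q^*$ to $Q$, while $\rho^{-1}$ maps $Q$ to $L^2$ and $L^2$ to $Q^*$. This gives meaning to \eqref{res}.

If all $\dim X^b\geq3$, then the classical Hardy inequality in each variable $x^b$ shows that $Q=H^1(X)$. It also gives the equivalence, noted above, between \eqref{H2} and the positivity of $-\Delta+(1+\eta)V$.

The next proposition shows that \eqref{H2} is the right hypothesis for both theorems.

\begin{proposition}[Necessity of the Hardy inequality]\label{P:nec}
Assume \eqref{H1}, suppose that $\fq$ is bounded below, and let $H$ be the Friedrichs extension. Then \eqref{H2} holds for some $\delta>0$ in each of the following cases:

\noindent{\rm(1)} $\|\rho^{-1}(H-z)^{-1}f\|_{L^2}\lesssim\|\rho f\|_{L^2}$ uniformly for $z\notin\R$ and $f\in L^2$.

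\noindent{\rm(2)} For every $b$, we have $d_b:=\dim X^b\geq3$ and $V_b\in L^{d_b/2}(X^b)$, and \eqref{inhom} holds with $Y=\tilde Y=X^b$ and $q=\tilde q=2$.
\end{proposition}

\begin{proof}
Let $w=\rho^{-1}$ in case (1) and $w=|V_b|^{1/2}$ in case (2). In both cases $w(H-z)^{-1}w$ is uniformly bounded for $\Im z>0$. In case (2), this follows by applying \eqref{inhom} to $F=1_{t<0}e^{-izt}f$, for which the integral equals $-ie^{-izt}(H-z)^{-1}f$ when $t<0$, and then using H\"older's inequality.

Let $E_0:=\min\{0,\inf\operatorname{spec}H\}$ and let $z$ tend to a real $E<E_0$. For $u\in C_c^\infty(X\setminus\Sigma)$, Cauchy--Schwarz gives
$$
\|wu\|_{L^2}^4\leq\langle(H-E)u,u\rangle\,\langle(H-E)^{-1}w^2u,w^2u\rangle\lesssim\langle(H-E)u,u\rangle\,\|wu\|_{L^2}^2 .
$$
Hence $\|wu\|_{L^2}^2\lesssim\fq(u)-E_0\|u\|_{L^2}^2$. In either case, it follows that for some $c>0$,
$$
-c\,\fq(u)\leq c\int|V||u|^2\,dx\leq\fq(u)-E_0\|u\|_{L^2}^2 .
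$$
So $H\geq E_0/(1+c)$, which forces $E_0=0$. This settles case (1). In case (2) we obtain $\|\nabla u\|_{L^2}^2\lesssim\fq(u)$, and the classical Hardy inequality yields \eqref{H2}.
\end{proof}

\subsection{Notation.}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$. In Sections~\ref{S:energy}--\ref{S:eig}, such constants depend only on $\Lambda$, $\delta$, and the subspaces $X^b$. An unadorned $\|\cdot\|$ is the norm of $L^2(X)$, and $\langle\cdot,\cdot\rangle$ is linear in its first argument. We set $r=|x|$ and denote the angular gradient by $\ang=\nabla-\frac xr\partial_r$. The gradient and Laplacian in the variable $x^b$ are $\nabla^b$ and $\Delta^b$, and $\varphi''$ is the Hessian of a function $\varphi$ on $X$.

We will use the weights
$$
W:=(1+\rho)^{-1} \qtq{and} w_R:=(R+|x|)^{-1} \qtq{for} R\geq1,
$$
as well as the norm $\|f\|_*:=\|W^{-1}f\|$ and the pointwise quantity
$$
[u]:=|u|+|\nabla u|+\rho^{-1}|u|.
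$$
Since $\rho\leq|x|$ and $\rho^{-1}=W(1+\rho^{-1})$, we have
\begin{equation}\label{ptw}
w_R\leq w_1\leq W\leq1 \qtq{and} \rho^{-1}|u|\leq W[u].
\end{equation}

\section{Weighted energy estimates}\label{S:energy}

In this section we replace \eqref{res} by an estimate at unit energy with bounded weights.

\begin{lemma}[Energy identities]\label{L:energy}
Let $u\in Q$, $z\in\C$, and $f=(H-z)u\in Q^*$. If $w\geq0$ is bounded and Lipschitz, then
\begin{gather}
\fq(wu)=\Re z\,\|wu\|^2+\big\||\nabla w|u\big\|^2+\Re\langle f,w^2u\rangle,\label{en}\\
\Im z\,\|u\|^2=-\Im\langle f,u\rangle.\label{im}
\end{gather}
If in addition $\Re z=1$, $f\in L^2$, and $|\nabla w|\leq w$, then
\begin{equation}\label{ell}
\|w[u]\|\lesssim\|wu\|+\|wf\|.
\end{equation}
\end{lemma}

\begin{proof}
Pair the equation with $w^2u$ and with $u$ to get the two identities. Then \eqref{ell} follows from \eqref{en} and \eqref{coer}.
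\end{proof}

Most of our work takes place in the following setting:
\begin{equation}\label{setting}
z=1+i\eps,\quad 0<|\eps|\leq1,\quad u\in D(H),\quad f=(H-z)u,\quad \|f\|_*<\infty .
\end{equation}

\begin{lemma}[Reduction to unit energy]\label{L:red}
Fix $\Lambda$, $\delta$, and the subspaces $X^b$. Then \eqref{res} holds uniformly over all potentials obeying \eqref{H1} and \eqref{H2} if and only if
\begin{equation}\label{unit}
\|W[u]\|\lesssim\|f\|_*
\end{equation}
holds uniformly over these potentials and all $z,u,f$ as in \eqref{setting}.
\end{lemma}

\begin{proof}
As $W\leq\rho^{-1}$, the estimates \eqref{res} and \eqref{ell} imply \eqref{unit}. For the converse, let $g\in L^2$, $f=\rho^{-1}g$, and $u=(H-z)^{-1}f$.

\noindent{\bf Case 1: $\Re z\leq|\Im z|$.} By \eqref{en} with $w=1$ and \eqref{im}, we have $\fq(u)\leq2\|g\|\|\rho^{-1}u\|$. Thus \eqref{H2} gives $\|\rho^{-1}u\|\lesssim\|g\|$.

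\noindent{\bf Case 2: $\Re z>|\Im z|>0$.} The rescaling $V_b\mapsto\lambda^2V_b(\lambda\,\cdot)$ preserves \eqref{H1} and \eqref{H2} with the same constants, so we may assume $\Re z=1$. Write
$$
u=u_0+(z+1)(H-z)^{-1}u_0 \qtq{with} u_0:=(H+1)^{-1}f.
$$
By Case 1, \eqref{ptw}, and \eqref{unit}, it suffices to show that $\|u_0\|_*\lesssim\|g\|$. Let $w=\min\{2+\rho,k\}$ with $k\geq2$. Then $|\nabla w|\leq\frac12w$ and $\rho^{-1}w\leq1+2\rho^{-1}$, so \eqref{en} gives
$$
\fq(wu_0)+\tfrac34\|wu_0\|^2\leq\|g\|\big(\|wu_0\|+2\|\rho^{-1}wu_0\|\big).
$$
By \eqref{H2}, $\|wu_0\|\lesssim\|g\|$. Now let $k\to\infty$.
\end{proof}

\section{Morawetz inequality}\label{S:mor}

To a real function $\varphi$ we associate the antisymmetric operator
$$
M_\varphi:=\nabla\varphi\cdot\nabla+\tfrac12\Delta\varphi .
$$
If $\nabla\varphi$ is tangent to the collision planes, then the commutator of $M_\varphi$ with $H$ can be estimated without any regularity of $V$.

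\begin{lemma}[Tangential commutators]\label{L:comm}
Let $\varphi\in C^\infty(X)$ be real, with bounded derivatives of orders one through four. Let $m$ be a bounded function such that $|\varphi''|\leq m$ and $|\nabla^b\varphi|\leq m|x^b|$ for all $b\in\B$. Then for $u,v\in D(H)$,
\begin{align}
\Big|\langle Hu,&M_\varphi v\rangle+\langle M_\varphi u,Hv\rangle-2\int\varphi''(\nabla u,\nabla\bar v)\,dx\Big|\notag\\
&\lesssim\int|\Delta^2\varphi||u||v|+m\Big(\frac{|u||\nabla v|+|\nabla u||v|}{\rho}+\frac{|u||v|}{\rho^2}\Big)\,dx.\label{comm}
\end{align}
In particular, if $m\lesssim w_R$ and $|\Delta^2\varphi|\lesssim w_R^2$, then {\rm RHS}\eqref{comm} $\lesssim\int w_RW[u][v]\,dx$.
\end{lemma}

\begin{proof}
Write $M=M_\varphi$. For $u,v\in C_c^\infty(X\setminus\Sigma)$, integration by parts gives
$$
\fq(Mu,v)+\fq(u,Mv)=\int2\varphi''(\nabla u,\nabla\bar v)-\tfrac12(\Delta^2\varphi)u\bar v+\sum_bV_b\dv(u\bar v\nabla\varphi)\,dx .
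$$
Since $V_b$ is constant along $X_b$, the derivatives along $X_b$ in the last term integrate to zero. Hence the right-hand side equals
$$
\mathfrak c(u,v):=\int2\varphi''(\nabla u,\nabla\bar v)-\tfrac12(\Delta^2\varphi)u\bar v+\sum_bV_b\big(\nabla^b\varphi\cdot\nabla^b(u\bar v)+u\bar v\Delta^b\varphi\big)\,dx .
$$
By hypothesis, all terms but the first are bounded by RHS\eqref{comm}. In particular, $\mathfrak c$ is a bounded form on $Q$. It remains to show that
\begin{equation}\label{commid}
\langle Hu,Mv\rangle+\langle Mu,Hv\rangle=\mathfrak c(u,v) \qtq{for} u,v\in D(H).
\end{equation}

Let $\Psi_s$ be the flow of $\nabla\varphi$ and let $U_su:=(\det D\Psi_s)^{1/2}u\circ\Psi_s$ be the unitary group generated by $M$. As $|\nabla^b\varphi|\leq C|x^b|$, the flow changes each $|x^b|$ by at most a factor $e^{C|s|}$. So $U_s$ preserves $C_c^\infty(X\setminus\Sigma)$ and is a strongly continuous group on $Q$. The computation above and density give
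$$
\fq(U_su,U_sv)-\fq(u,v)=\int_0^s\mathfrak c(U_tu,U_tv)\,dt \qtq{for all} u,v\in Q.
$$
Replacing $v$ by $U_{-s}v$, we find that for $u,v\in D(H)$,
$$
\langle U_su-u,Hv\rangle-\langle Hu,U_{-s}v-v\rangle=\int_0^s\mathfrak c(U_tu,U_{t-s}v)\,dt .
$$
Dividing by $s$ and letting $s\to0$ proves \eqref{commid}. The last claim of the lemma follows from \eqref{ptw}.
\end{proof}

From now on, in the setting \eqref{setting} we write
$$
S:=\|W[u]\|+\|f\|_* .
$$
This quantity is finite because $u\in Q$.

\begin{proposition}[Morawetz inequality]\label{P:mor}
In the setting \eqref{setting}, for all $R\geq1$,
\begin{align}
R^2\|w_R[u]\|^2&\lesssim RS\|f\|_*+S^2,\label{mor1}\\
\|w_1^{1/2}\ang u\|^2&\lesssim S\|f\|_*+S\|w_1[u]\|.\label{mor2}
\end{align}
In particular, $\|w_R[u]\|\lesssim R^{-1/2}S$ and $\|w_1^{1/2}\ang u\|\lesssim S$.
\end{proposition}

\begin{proof}
Let $\varphi$ be a smooth radial function with $\partial_r\varphi=\arctan(r/R)$. Its Hessian has the radial eigenvalue $R/(R^2+r^2)\sim Rw_R^2$ and the angular eigenvalue $r^{-1}\arctan(r/R)\sim w_R$. Moreover, $|\nabla^b\varphi|\lesssim w_R|x^b|$ and $|\Delta^2\varphi|\lesssim w_R^3$.

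As $\langle u,M_\varphi u\rangle$ is purely imaginary and $|M_\varphi u|\lesssim[u]$, we obtain from \eqref{ell} with $w=1$ that
$$
|\Re\langle Hu,M_\varphi u\rangle|\lesssim\|f\|_*\|W[u]\|+|\eps|\,\|u\|\big(\|u\|+\|f\|\big)\lesssim S\|f\|_* .
$$
In the last step we used $|\eps|\|u\|^2\leq\|f\|_*\|Wu\|$ and $|\eps|\|u\|\leq\|f\|$, which follow from \eqref{im}. Lemma~\ref{L:comm} with $v=u$ now gives
\begin{equation}\label{mor0}
R\|w_R\nabla u\|^2+\|w_R^{1/2}\ang u\|^2\lesssim S\|f\|_*+S\|w_R[u]\| .
\end{equation}
Taking $R=1$ proves \eqref{mor2}.

Next, \eqref{en} shows that $\|w_Ru\|^2\leq\fq(w_Ru)+\|w_Rf\|\|w_Ru\|$. Using \eqref{coer}, \eqref{ptw}, and $w_R\leq R^{-1}$, we deduce
$$
\|w_R[u]\|\lesssim\|w_R\nabla u\|+\|w_R^2u\|+\|w_R\rho^{-1}u\|+\|w_Rf\|\lesssim\|w_R\nabla u\|+R^{-1}S .
$$
Together with \eqref{mor0}, this gives $R^2\|w_R[u]\|^2\lesssim RS\|f\|_*+SR\|w_R[u]\|+S^2$, and \eqref{mor1} follows.
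\end{proof}

\section{Comparison with subsystems}\label{S:sub}

We prove Theorem~\ref{T:res} by induction on $n=\dim X$. Throughout this section and the next, we assume that it holds in dimension $n-1$. The goal of this section is to prove \eqref{unit} up to a compactly supported error.

For a unit vector $\om\in X$, let
$$
\B_\om:=\{b\in\B:\om\in X_b\},\qquad V_\om:=\sum_{b\in\B_\om}V_b(x^b),\qquad H_\om:=-\Delta+V_\om .
$$
Thus $H_\om$ retains the interactions that do not decay in the direction $\om$. We define $\Sigma_\om$, $\rho_\om$, $W_\om$, $\fq_\om$, and $[v]_\om$ as before, with $\B_\om$ in place of $\B$. If $\B_\om$ is empty, we set $\rho_\om^{-1}=W_\om=0$. The induction hypothesis is used only when $\B_\om$ is non-empty. This never happens if $n=1$, so our argument includes the base case.

\begin{lemma}[Subsystems]\label{L:sub}
Suppose $\B_\om\neq\varnothing$. Then $H_\om$ obeys \eqref{H2}, \eqref{res}, and \eqref{unit}, with $\rho_\om$ in place of $\rho$. Moreover,
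\begin{equation}\label{kato}
\|\rho_\om^{-1}v\|^2\lesssim\|v\|\,\|(H_\om-E)v\| \qtq{for all} E\in\R \text{ and } v\in D(H_\om).
\end{equation}
\end{lemma}

\begin{proof}
Let $u\in C_c^\infty(X\setminus\Sigma_\om)$. Apply \eqref{H2} to $u(\cdot-t\om)$ and let $t\to\infty$. The terms with $b\notin\B_\om$ disappear, leaving $\fq_\om(u)\geq\delta\|\rho_\om^{-1}u\|^2$.

For $b\in\B_\om$ we have $X^b\subseteq\om^\perp$. Hence $H_\om=-\partial_\om^2+H^\om$, where $H^\om$ is an operator of the form \eqref{H1} on $\om^\perp$. Testing on product functions that vary slowly along $\om$ shows that $H^\om$ obeys \eqref{H2} with the same $\delta$. By induction it obeys \eqref{res}. After a Fourier transform along $\om$, the resolvent of $H_\om$ becomes $(H^\om+\xi^2-z)^{-1}$. So $H_\om$ obeys \eqref{res}, and hence \eqref{unit}.

For $z=E+i\eps$ with $\eps>0$, the resolvent identity now gives
$$
2\eps\big\|\rho_\om^{-1}(H_\om-z)^{-1}\big\|_{L^2\to L^2}^2=\big\|\rho_\om^{-1}\big((H_\om-z)^{-1}-(H_\om-\bar z)^{-1}\big)\rho_\om^{-1}\big\|_{L^2\to L^2}\lesssim1 .
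$$
Thus $\|\rho_\om^{-1}v\|^2\lesssim\eps^{-1}\|(H_\om-E)v\|^2+\eps\|v\|^2$. Optimizing in $\eps$ proves \eqref{kato}.
\end{proof}

We next choose the cones. Let $\Gamma_\om(\theta):=\{x\neq0:|\frac x{|x|}-\om|<\theta\}$. For each $\om$, choose $0<\theta_\om\leq\frac18$ and $c_\om>0$ so that $|x^b|\geq c_\om|x|$ on $\Gamma_\om(2\theta_\om)$ for all $b\notin\B_\om$. Fix a finite set $\Omega$ such that the cones $\Gamma_\om(\theta_\om)$ with $\om\in\Omega$ cover $X\setminus\{0\}$.

For each $\om\in\Omega$, fix three smooth cutoffs with values in $[0,1]$, of the form
$$
\chi_j(x)=\kappa_j(|x|)\,\eta_j\big(\tfrac{\om\cdot x}{|x|}\big) \qtq{with} \kappa_j=1\text{ on }[4,\infty),\quad j=1,2,3.
$$
We require that $\chi_1=1$ on $\Gamma_\om(\theta_\om)\cap\{|x|\geq4\}$, that $\chi_{j+1}=1$ near $\supp\chi_j$, and that $\supp\chi_3\subset\Gamma_\om(2\theta_\om)\cap\{|x|>1\}$. These choices depend only on the subspaces $X^b$. We have $W_\om\leq W$ everywhere, while
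\begin{equation}\label{oncone}
|V-V_\om|\lesssim w_1^2,\quad \rho^{-1}\lesssim\rho_\om^{-1}+w_1,\quad W\lesssim W_\om+w_1 \qtq{on} \supp\chi_3 .
\end{equation}
In particular, multiplication by $\chi_j$ maps $D(H)$ into $D(H_\om)$.

A first consequence is that approximate eigenfunctions living far from the origin cannot concentrate near $\Sigma$.

\begin{lemma}\label{L:ext}
If $v\in D(H)$ is supported in $\{|x|\geq R\}$ with $R\geq4$, and $E\in\R$, then
$$
\|\rho^{-1}v\|^2\lesssim\|v\|\big(\|(H-E)v\|+R^{-1}\|v\|_{H^1}\big).
$$
\end{lemma}

\begin{proof}
For each $\om\in\Omega$, \eqref{oncone} gives $\|\rho^{-1}\chi_1v\|\lesssim\|\rho_\om^{-1}\chi_1v\|+R^{-1}\|v\|$ and
$$
\|(H_\om-E)\chi_1v\|\lesssim\|(H-E)v\|+R^{-1}\|v\|_{H^1}.
$$
Apply \eqref{kato} to $\chi_1v$ when $\B_\om\neq\varnothing$, and sum over $\om\in\Omega$.
\end{proof}

The next estimate is the heart of the paper.

\begin{proposition}[Estimate in a cone]\label{P:cone}
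In the setting \eqref{setting}, for all $\om\in\Omega$ and $R\geq1$,
\begin{equation}\label{cone}
\|W\chi_1u\|\lesssim\|f\|_*+\|w_1^{1/2}\ang u\|+R\|w_1[u]\|+R^{-1/2}S .
\end{equation}
\end{proposition}

\begin{proof}
If $\B_\om$ is empty, this follows from \eqref{oncone}. Otherwise $w_1\leq W_\om$, so $W\lesssim W_\om$ on $\supp\chi_3$, and it suffices to estimate $\|W_\om\chi_1u\|$.

We argue by duality. Given $g$ with $\|W_\om^{-1}g\|\leq1$, let $v:=(H_\om-\bar z)^{-1}g$. Lemma~\ref{L:sub} and Proposition~\ref{P:mor}, applied to $H_\om$, show that
\begin{equation}\label{dual}
\|W_\om[v]_\om\|+\|w_1^{1/2}\ang v\|+R^{1/2}\|w_R[v]_\om\|\lesssim1 .
\end{equation}
Let $\tilde f:=\chi_3\big(f-(V-V_\om)u\big)$. Then $(H_\om-z)(\chi_3u)=\tilde f$ near $\supp\chi_2$, and by \eqref{oncone},
\begin{equation}\label{ftilde}
\|W_\om^{-1}\tilde f\|\lesssim\|f\|_*+\|w_1u\| .
\end{equation}
Let $P$ be the Fourier projection onto $\{|\xi\cdot\om|\leq\frac14\}$. It commutes with $W_\om$ and with $H_\om$. We treat $(1-P)\chi_1u$ and $P\chi_1u$ separately.

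\smallskip
\noindent{\bf Case 1: Large momentum along $\om$.} Let $\varphi(x):=(\om\cdot x)\chi_2(x)$. By the form of $\chi_2$,
$$
\nabla\varphi(x)=c_1(x)\,\om+c_2(x)\,x \qtq{with} |c_1|\lesssim1 \qtq{and} |c_2|\lesssim w_1 .
$$
For $b\in\B_\om$ we have $\om^b=0$, and so $|\nabla^b\varphi|\lesssim w_1|x^b|$. Moreover, $\varphi$ is homogeneous of degree one for $|x|\geq4$. Hence $|\varphi''|\lesssim w_1$ and $|\Delta^2\varphi|\lesssim w_1^3$, and $\varphi''(x)x=0$ for $|x|\geq4$. The last property gives
$$
|\varphi''(\nabla u,\nabla\bar v)|\lesssim w_1|\ang u||\ang v|+w_1^2|\nabla u||\nabla v| .
$$

Apply Lemma~\ref{L:comm} to the operator $H_\om$ and the functions $\chi_3u$ and $v$. The terms containing $z$ cancel because $M_\varphi$ is antisymmetric. As $[\chi_3u]_\om\lesssim[u]$, we obtain
$$
\big|\langle\tilde f,M_\varphi v\rangle+\langle M_\varphi u,g\rangle\big|\lesssim\int w_1|\ang u||\ang v|+w_1W[u][v]_\om\,dx .
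$$
Since $w_1\leq w_R+Rw_1^2$, the last term contributes at most
$$
\|W[u]\|\,\|w_R[v]_\om\|+R\|w_1[u]\|\,\|w_1[v]_\om\|\lesssim R^{-1/2}S+R\|w_1[u]\| .
$$
Using \eqref{dual} and \eqref{ftilde} for the other terms, we get $|\langle M_\varphi u,g\rangle|\lesssim\text{RHS\eqref{cone}}$. Taking the supremum over $g$ gives the same bound for $\|W_\om M_\varphi u\|$. Finally, $M_\varphi=\partial_\om$ near $\supp\chi_1$, and so
$$
\|W_\om(1-P)\chi_1u\|\leq4\|W_\om\partial_\om(\chi_1u)\|\lesssim\|W_\om M_\varphi u\|+\|w_1u\|\lesssim\text{RHS\eqref{cone}}.
$$

\smallskip
\noindent{\bf Case 2: Small momentum along $\om$.} To estimate $\|W_\om P\chi_1u\|$, it suffices to bound $\langle\chi_1u,g\rangle$ when $g=Pg$. In this case $v=Pv$ as well. We have
$$
\langle\chi_1u,g\rangle=\langle(H_\om-z)\chi_1u,v\rangle=\big\langle\chi_1\tilde f-2\nabla\chi_1\cdot\nabla u-(\Delta\chi_1)u,\,v\big\rangle .
$$
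As $x\cdot\nabla\chi_1=0$ for $|x|\geq4$, we have $|\nabla\chi_1\cdot\nabla u|\lesssim w_1\chi_2|\ang u|+w_1^2|\nabla u|$. Thus by \eqref{dual} and \eqref{ftilde},
$$
|\langle\chi_1u,g\rangle|\lesssim\|f\|_*+\|w_1[u]\|+\|w_1^{1/2}\ang u\|\,\|\psi v\| \qtq{with} \psi:=w_1^{1/2}\chi_2 .
$$
It remains to show that $\|\psi v\|\lesssim1$.

Note that $|\nabla\psi|\lesssim w_1^{3/2}$, and that $\|\rho_\om^{-1}v\|\lesssim1$ by \eqref{ptw} and \eqref{dual}. So \eqref{en}, applied to $H_\om$, gives
$$
\|\psi v\|^2\leq\fq_\om(\psi v)+|\langle g,\psi^2v\rangle|\leq\|\nabla(\psi v)\|^2+C,
$$
and hence $\|\psi v\|\leq\|\psi\nabla v\|+C$. On $\supp\psi$ we have $|\frac x{|x|}-\om|\leq\frac14$, so that $|\nabla v|\leq|\ang v|+|\partial_\om v|+\frac14|\nabla v|$. Using \eqref{dual} again, we deduce
\begin{equation}\label{43}
\|\psi v\|\leq\tfrac43\|\psi\,\partial_\om v\|+C .
\end{equation}

Choose a Schwartz function $k$ on $\R$ such that $\hat k(\xi)=\int e^{-is\xi}k(s)\,ds$ equals $i\xi$ on $[-\frac14,\frac14]$ and obeys $|\hat k|\leq\frac12$. As $v=Pv$, we have $\partial_\om v=k*v$, where the convolution is taken along $\om$. Now
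$$
|\psi(x)-\psi(x-s\om)|\lesssim(1+|s|)^{5/2}\,w_1(x-s\om)^{3/2},
$$
and so by Minkowski's inequality and \eqref{dual},
$$
\|\psi\,\partial_\om v\|\leq\|k*(\psi v)\|+C\|w_1v\|\leq\tfrac12\|\psi v\|+C .
$$
Inserting this in \eqref{43} gives $\|\psi v\|\leq\frac23\|\psi v\|+C$. As $\psi v\in L^2$, the proof is complete.
\end{proof}

\begin{corollary}\label{C:compact}
There exists $R_1$, depending only on $\Lambda$, $\delta$, and the subspaces $X^b$, such that in the setting \eqref{setting},
$$
\|W[u]\|\lesssim\|f\|_*+\|u\|_{L^2(|x|\leq R_1)} .
$$
\end{corollary}

\begin{proof}
Sum \eqref{cone} over $\om\in\Omega$, noting that $W\lesssim w_1$ for $|x|\leq4$. By \eqref{ell} and \eqref{mor2},
$$
S\lesssim\|f\|_*+\big(S\|f\|_*+S\|w_1[u]\|\big)^{1/2}+R\|w_1[u]\|+R^{-1/2}S .
$$
Fixing $R$ large and using \eqref{ell} once more, we get $S\lesssim\|f\|_*+\|w_1u\|$. For $|x|\geq R_1$ we have $w_1\leq2w_{R_1}$. So by Proposition~\ref{P:mor}, this region contributes $O(R_1^{-1/2}S)$ to $\|w_1u\|$, which can be absorbed when $R_1$ is large.
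\end{proof}

\section{Positive eigenvalues and the resolvent estimate}\label{S:eig}

To remove the last term in Corollary~\ref{C:compact}, we must show that $H$ has no positive eigenvalues. Our potentials are neither relatively compact in their own variables nor differentiable, so we cannot simply quote \cite{FH}. We follow the method of that paper, with Lemma~\ref{L:ext} in place of the Mourre estimate.

\begin{proposition}[Absence of positive eigenvalues]\label{P:eig}
If $u\in D(H)$ and $Hu=u$, then $u=0$.
\end{proposition}

\begin{proof}
Let $R\geq4$ and $0<\gamma\leq1$ be parameters to be chosen. Let $\kappa$ be a smooth function that vanishes for $|x|\leq R$ and equals one for $|x|\geq2R$. Then $f:=(H-1)(\kappa u)\in L^2$ is supported in $\{R\leq|x|\leq2R\}$.

Suppose that $e^{\tau r}\kappa u\in Q$ for some $\tau\geq0$; this is true for $\tau=0$. For $L\geq1$, define
$$
\Phi(r):=\tau r+\gamma\tfrac{Lr}{L+r},\qquad v:=e^\Phi\kappa u,\qquad F:=e^\Phi f,\qquad \lambda:=\sqrt{1+\tau^2}.
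$$
As $\Phi-\tau r$ is bounded, $v\in Q$. We will estimate
$$
K:=\|\nabla v\|+\|\rho^{-1}v\|+\lambda\|v\|+R\|F\|,
$$
with implicit constants independent of $\tau$, $L$, $R$, and $\gamma$.

Let $A:=x\cdot\nabla+\frac n2$ and $\alpha:=\Phi'(r)/r\geq0$, and let a dot denote $r\partial_r$. Then
\begin{equation}\label{conj}
\big(H-1-(\Phi')^2\big)v+2M_\Phi v=F \qtq{with} M_\Phi=\alpha A+\tfrac12\dot\alpha .
\end{equation}
In particular, $v\in D(H)$. On the support of $v$,
\begin{equation}\label{Phi}
\alpha+|\dot\alpha|+|\ddot\alpha|\lesssim\lambda R^{-1} \qtq{and} |(\Phi')^2-\tau^2|+|r\partial_r(\Phi')^2|\lesssim\gamma\lambda .
\end{equation}
Pairing \eqref{conj} with $v$ and taking real parts gives $\lambda^2\|v\|^2\leq\fq(v)+\|F\|\|v\|$. Hence
\begin{equation}\label{K}
K\lesssim\|\nabla v\|+\|\rho^{-1}v\|+R\|F\| .
\end{equation}

\smallskip
\noindent{\bf Step 1: A virial estimate.} Fix a non-negative $\beta_0\in C_c^\infty([0,\infty))$ equal to one on $[0,1]$. For $T>2R$, let $\beta(r):=\beta_0(r/T)$ and let $\varphi$ be radial with $\nabla\varphi=\beta x$, so that $M_\varphi=\beta A+\frac12\dot\beta$. We pair \eqref{conj} with $M_\varphi v$ and examine each term.

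The Hessian $\varphi''$ is bounded uniformly in $T$ and equals the identity for $|x|\leq T$. Also, $|\nabla^b\varphi|\lesssim|x^b|$ and $\Delta^2\varphi=O(T^{-2})$. So Lemma~\ref{L:comm} gives
$$
\Re\langle Hv,M_\varphi v\rangle=\|\nabla v\|^2+O\big(\|\rho^{-1}v\|K\big)+o(1) \qtq{as} T\to\infty .
$$
Using $\Re(\bar vAv)=\frac12\dv(x|v|^2)$ and \eqref{Phi}, we find
\begin{align*}
\Re\big\langle(1+(\Phi')^2)v,M_\varphi v\big\rangle&=-\tfrac12\int\beta\,r\partial_r(\Phi')^2\,|v|^2\,dx=O(\gamma K^2),\\
\Re\langle M_\Phi v,M_\varphi v\rangle&=\int\alpha\beta|Av|^2+\tfrac14\big(\dot\alpha\dot\beta-(r\partial_r)^2(\alpha\beta)\big)|v|^2\,dx\\
&=\int\alpha\beta|Av|^2\,dx+O(R^{-1}K^2).
\end{align*}
Lastly, $|\langle F,M_\varphi v\rangle|\lesssim R\|F\|K$. Letting $T\to\infty$ and using Fatou's lemma, we obtain
\begin{equation}\label{virial}
\|\nabla v\|^2+\|\alpha^{1/2}Av\|^2\lesssim\|\rho^{-1}v\|K+(\gamma+R^{-1})K^2+R\|F\|K .
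\end{equation}

\smallskip
\noindent{\bf Step 2: The contribution of the potential is small.} By \eqref{virial}, $\|\alpha^{1/2}Av\|\lesssim K$. Therefore \eqref{conj} and \eqref{Phi} give
$$
\|(H-\lambda^2)v\|\lesssim\gamma\lambda\|v\|+(\lambda/R)^{1/2}K+(\lambda/R)\|v\|+\|F\|\lesssim(\gamma+R^{-1/2})\lambda K .
$$
As $\lambda\|v\|\leq K$, Lemma~\ref{L:ext} yields $\|\rho^{-1}v\|^2\lesssim(\gamma+R^{-1/2})K^2$. Combining this with \eqref{K} and \eqref{virial}, we get
$$
K^2\lesssim(\gamma+R^{-1/2})^{1/2}K^2+R\|F\|K .
$$
We now fix $\gamma$ small and $R$ large, independently of $\tau$ and $L$, and conclude that
$$
\|e^\Phi\kappa u\|_Q\lesssim R\|F\|\leq Re^{2(\tau+\gamma)R}\|f\| .
$$

\smallskip
\noindent{\bf Step 3: Iteration.} Letting $L\to\infty$ shows that $e^{(\tau+\gamma)r}\kappa u$ belongs to $Q$ and obeys the same bound. By induction,
$$
\|e^{\tau(r-2R)}\kappa u\|\lesssim R\|f\| \qtq{for} \tau=\gamma,2\gamma,3\gamma,\dots
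$$
Hence $u=0$ for $|x|>2R$. The potential is locally bounded on $X\setminus\Sigma$. Each component of this set is an open cone, and so meets $\{|x|>2R\}$. Classical unique continuation \cite[Theorem~17.2.6]{Hor} states that an $H^1_{\rm loc}$ solution of $\Delta u=Uu$ on a connected open set, with $U$ locally bounded, vanishes identically if it vanishes on a non-empty open subset. Therefore $u=0$.
\end{proof}

We can now close the induction.

\begin{proof}[Proof of Theorem~\ref{T:res}]
By Lemma~\ref{L:red}, it suffices to prove \eqref{unit}. If it fails, there are potentials $V^{(j)}$ obeying \eqref{H1} and \eqref{H2} with the given $\Lambda$ and $\delta$, and $z_j=1+i\eps_j$, $u_j$, $f_j$ as in \eqref{setting}, such that
$$
\|W[u_j]\|=1 \qtq{and} \|f_j\|_*\to0 .
$$
By Corollary~\ref{C:compact}, $\|u_j\|_{L^2(|x|\leq R_1)}\gtrsim1$ for large $j$. By \eqref{im}, $|\eps_j|\|u_j\|^2\leq\|f_j\|_*$, and so $\eps_j\to0$.

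Passing to a subsequence, we may assume that $u_j\to u$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. Then $u\neq0$. We may also assume that $|y|^2V_b^{(j)}(y)$ converges weak-$*$ in $L^\infty(X^b)$ for each $b$, and we call the limit $|y|^2V_b(y)$. The resulting potential $V$ obeys \eqref{H1} and \eqref{H2}, and $-\Delta u+Vu=u$ in the sense of distributions on $X\setminus\Sigma$.

Apply \eqref{mor1} to $u_j$ and let $j\to\infty$ with $R$ fixed. This gives $\|Rw_R[u]\|\lesssim1$ uniformly in $R$. As $Rw_R\uparrow1$, we conclude that $u\in Q$. Thus $u$ is an eigenfunction of $-\Delta+V$ with eigenvalue one, which contradicts Proposition~\ref{P:eig}.
\end{proof}

\section{Strichartz estimates}\label{S:str}

In this section all $\dim X^b\geq3$, so that $Q=H^1(X)$. We write $\E=L^q_tL^p_YL^2_{Y^\perp}$ for an admissible space, $\E'$ for the space with the dual exponents, and
$$
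\D_0F(t):=\int_{-\infty}^te^{i(t-s)\Delta}F(s)\,ds,\qquad \D F(t):=\int_{-\infty}^te^{-i(t-s)H}F(s)\,ds .
$$

For $V=0$, the estimates \eqref{hom} and \eqref{inhom} are known. Indeed, the free flow in the $Y^\perp$ variables is unitary on $L^2(Y^\perp)$. So \eqref{hom}, and \eqref{inhom} with $\tilde Y=Y$, are the estimates of Keel and Tao \cite{KT} for functions with values in a Hilbert space; see also \cite{Hong}. When $(q,\tilde q)\neq(2,2)$ we have $\tilde q'<q$, and \eqref{inhom} follows from \eqref{hom} by the Christ--Kiselev lemma \cite{CK}.

We pass from $-\Delta$ to $H$ by Duhamel's formula, as in \cite{RS,BPST1,BM}. At the endpoint $q=2$, this requires a free estimate in which the subspace carrying the weight is unrelated to $Y$. We begin with sources supported in a slab. The idea of writing the solution as a free wave cut off to a half-space, plus a better term, appears in the work of Ionescu and Kenig \cite{IK}.

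\begin{lemma}[Sources in a slab]\label{L:slab}
Let $x_1=e\cdot x$ for a unit vector $e$, let $D_1=-i\partial_1$, and let $\beta\in C_c^\infty((0,\infty))$. If $F$ has compact support in time and is supported in a slab $\{|x_1-c|\leq1\}$, then
$$
\|\D_0\beta(D_1)F\|_\E\lesssim\|F\|_{L^2_{t,x}} .
$$
\end{lemma}

\begin{proof}
We may take $c=0$. Let
$$
u_+:=\D_0\beta(D_1)F,\qquad v(t):=\int_\R e^{i(t-s)\Delta}\beta(D_1)F(s)\,ds,\qquad u_-:=u_+-v .
$$
By non-stationary phase, the kernel $\frac1{2\pi}\int e^{i(x_1\xi-t\xi^2)}\beta(\xi)\,d\xi$ and its $x_1$ derivative are $O((1+|t|+|x_1|)^{-3})$ on $\{t\geq0,\ x_1\leq2\}$ and on $\{t\leq0,\ x_1\geq-2\}$. The flow in the other spatial variables is unitary. So Young's inequality in $(t,x_1)$ gives
\begin{equation}\label{half}
\|1_{x_1\leq1}\,\partial_1^ju_+\|_{L^2_{t,x}}+\|1_{x_1\geq-1}\,\partial_1^ju_-\|_{L^2_{t,x}}\lesssim\|F\|_{L^2_{t,x}} \qtq{for} j=0,1 .
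\end{equation}
In particular, $v$ and $\partial_1v$ obey this bound on the slab. Using this fact with $|\beta|^2$ in place of $\beta$, we get
$$
\|v(0)\|^2=\int_\R\langle\bar\beta(D_1)v(s),F(s)\rangle\,ds\lesssim\|F\|_{L^2_{t,x}}^2 .
$$
As $v$ is a free wave, it follows that $\|v\|_\E\lesssim\|F\|_{L^2_{t,x}}$.

Let $\theta(x_1)$ be smooth, equal to zero for $x_1\leq-1$ and to one for $x_1\geq1$. Set $h:=u_+-\theta v=(1-\theta)u_++\theta u_-$. Then
$$
(\partial_t-i\Delta)h=\beta(D_1)F+i(2\theta'\partial_1v+\theta''v).
$$
By \eqref{half}, both $h$ and $(\partial_t-i\Delta)h$ have $L^2_{t,x}$ norm $O(\|F\|_{L^2_{t,x}})$. On a time interval $I$ of unit length, Duhamel's formula and the homogeneous free estimate give
$$
\|1_Ih\|_\E\lesssim\|1_Ih\|_{L^2_{t,x}}+\|1_I(\partial_t-i\Delta)h\|_{L^2_{t,x}} .
$$
Since $q\geq2$, we may sum over $I$ to obtain $\|h\|_\E\lesssim\|F\|_{L^2_{t,x}}$. The lemma follows because $u_+=h+\theta v$.
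\end{proof}

\begin{proposition}[Weighted sources]\label{P:free}
For every admissible space $\E$,
\begin{equation}\label{free}
\|\D_0\rho^{-1}G\|_\E\lesssim\|G\|_{L^2_{t,x}} \qtq{and} \|\rho^{-1}\D_0F\|_{L^2_{t,x}}\lesssim\|F\|_{\E'} .
\end{equation}
\end{proposition}

\begin{proof}
The second estimate follows from the first by duality and time reversal. For the first, we may assume that $G$ has compact support in $\R\times(X\setminus\Sigma)$. Splitting $G$ according to which $|x^b|$ is smallest, we may replace $\rho$ by $|y|$, where $y=x^b$ for a single $b$. Write $Z=X^b$ and $d=\dim Z\geq3$, and let $P_\nu$, $\nu\in2^\Z$, be smooth Littlewood--Paley projections in the variable $y$.

\smallskip
\noindent{\bf Step 1: One frequency.} Choose $\beta\in C_c^\infty((0,\infty))$ and $\phi\in C_c^\infty(Z)$, supported in the unit ball, so that neither $\sum_{j,\pm}\beta(\pm\xi_j)$ nor $\hat\phi(\xi)$ vanishes on the support of the symbol of $P_1$. Then
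$$
P_1F=m(D_y)\sum_{j=1}^d\sum_\pm\beta(\pm D_{y_j})(\phi*F) \qtq{with} m\in C_c^\infty(Z),
$$
where the convolution is taken in $y$. By Minkowski's inequality, $m(D_y)$ is bounded on $\E$.

Suppose $F$ is supported in $\{|y|\leq R\}$, where now $R>0$ is arbitrary. Then $\phi*F$ is supported in $\{|y|\leq R+1\}$ and has norm $O(\min\{1,R^{d/2}\}\|F\|_{L^2_{t,x}})$. Cutting it into $O(1+R)$ slabs and using Lemma~\ref{L:slab} and Cauchy--Schwarz, we find
$$
\|\D_0P_1F\|_\E\lesssim(1+R)^{\frac12}\min\{1,R^{\frac d2}\}\|F\|_{L^2_{t,x}}\lesssim R\min\{R,R^{-1}\}^{\frac12}\|F\|_{L^2_{t,x}} .
$$
The last step uses $d\geq3$. Let $G_R:=1_{R/2<|y|\leq R}\,G$ for $R\in2^\Z$. By scaling,
$$
\|P_\nu\D_0|y|^{-1}G_R\|_\E\lesssim\min\{\nu R,(\nu R)^{-1}\}^{\frac12}\|G_R\|_{L^2_{t,x}},
$$
and Schur's test gives
\begin{equation}\label{sq}
\sum_{\nu\in2^\Z}\|P_\nu\D_0|y|^{-1}G\|_\E^2\lesssim\|G\|_{L^2_{t,x}}^2 .
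\end{equation}

\smallskip
\noindent{\bf Step 2: Summing the frequencies.} Let $B:=L^p_YL^2_{Y^\perp}$. In view of \eqref{sq} and $q\geq2$, it remains to show that
\begin{equation}\label{LP}
\|u\|_B^2\lesssim\sum_\nu\|P_\nu u\|_B^2 \qtq{for} u\in L^2(X).
\end{equation}
As $Z$ and $Y$ are unrelated, we use transference \cite{CW}. Let $\tilde P_\nu$ be fattened projections, so that $\tilde P_\nu P_\nu=P_\nu$, and let $T=\sum\epsilon_\nu\tilde P_\nu$ be a finite sum with signs $\epsilon_\nu=\pm1$. By the Mikhlin theorem for Hilbert-valued functions and Fubini, this multiplier is uniformly bounded on $L^p(Z;B)$, where it acts in an auxiliary variable $y'\in Z$. Apply this bound to
$$
y'\mapsto L^{-d/p}\phi(y'/L)\,u(\cdot+y') \qtq{with} u\in B.
$$
Translations are isometries of $B$, and $T$ has a Schwartz kernel. Letting $L\to\infty$ therefore shows that $T$ is uniformly bounded on $B$.

Now take the signs to be independent and random. For any finite set of frequencies,
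$$
\Big\|\sum P_\nu u\Big\|_B=\Big\|\mathbb E\,T\sum\epsilon_\nu P_\nu u\Big\|_B\lesssim\mathbb E\Big\|\sum\epsilon_\nu P_\nu u\Big\|_B\lesssim\Big(\sum\|P_\nu u\|_B^2\Big)^{\frac12},
$$
by the inequalities of Khintchine and Minkowski and the fact that $2\leq p<\infty$. Fatou's lemma now gives \eqref{LP}.
\end{proof}

It remains to combine Proposition~\ref{P:free} with the resolvent estimate.

\begin{proof}[Proof of Theorem~\ref{T:str}]
Theorem~\ref{T:res} implies the smoothing estimates
\begin{equation}\label{smooth}
\|\rho^{-1}e^{-itH}f\|_{L^2_{t,x}}\lesssim\|f\| \qtq{and} \|\rho^{-1}\D\rho^{-1}G\|_{L^2_{t,x}}\lesssim\|G\|_{L^2_{t,x}},
\end{equation}
for $f\in L^2$ and $G$ vanishing for large negative times. This is Kato's argument \cite{Kato}. Multiply by $e^{-\eps t}$ and take the Fourier transform in time. Then $\D$ becomes $-i(H-\tau-i\eps)^{-1}$, and the second estimate follows from Plancherel's theorem on letting $\eps\downarrow0$. Adding its time-reversed version gives the $TT^*$ form of the first estimate.

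We will repeatedly use that $\rho^2V$ is bounded. For $f\in H^1$ and $t\geq0$, Duhamel's formula
$$
e^{-itH}f=e^{it\Delta}f-i\D_0\big(1_{s\geq0}Ve^{-isH}f\big)(t)
$$
holds in $H^{-1}$. Together with \eqref{free} and \eqref{smooth}, it proves \eqref{hom} for positive times. Time reversal and density give the general case.

For $F\in C_c^\infty(\R\times X)$ we have the two Duhamel formulas
$$
\D F=\D_0F-i\D V\D_0F \qtq{and} \D F=\D_0F-i\D_0V\D F .
$$
Let $\tilde\E$ be the space associated to $(\tilde Y,\tilde q,\tilde p)$. By the first formula, \eqref{smooth}, and \eqref{free}, we have $\|\rho^{-1}\D F\|_{L^2_{t,x}}\lesssim\|F\|_{\tilde\E'}$. The second formula and \eqref{free} then give
$$
\|\D F-\D_0F\|_\E\lesssim\|F\|_{\tilde\E'} .
$$
Thus \eqref{inhom} holds for $H$ whenever it holds for $-\Delta$.

Finally, for $f,g\in H^1$,
$$
\Big|\tfrac d{dt}\langle e^{it\Delta}f,e^{-itH}g\rangle\Big|\lesssim\|\rho^{-1}e^{it\Delta}f\|\,\|\rho^{-1}e^{-itH}g\| .
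$$
By \eqref{smooth}, which also applies when $V=0$, the two factors have $L^2_t$ norms $O(\|f\|)$ and $O(\|g\|)$. Hence both $e^{itH}e^{it\Delta}$ and its inverse converge strongly as $t\to\pm\infty$, and so the limits are unitary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:sob}]
We use the interpolation approach to Sobolev norms that was applied to $\mathcal L_a$ in \cite{ZZ}. Let $\eps>0$. As $V\geq0$, the heat kernel of $H$ is dominated by that of $-\Delta$, and so $|(H+\eps)^{-1}g|\leq(-\Delta+\eps)^{-1}|g|$. For $1<p_1<\frac d2$, the classical Hardy inequality in the variable $x^b$ (see \cite[Lemma~3.1]{KMVZZ}) and the boundedness of Riesz transforms give
$$
\big\||x^b|^{-2}h\big\|_{L^{p_1}}\lesssim\|\Delta^bh\|_{L^{p_1}}\lesssim\|\Delta h\|_{L^{p_1}} .
$$
Hence $(-\Delta+\eps)(H+\eps)^{-1}=1-V(H+\eps)^{-1}$ is bounded on $L^{p_1}$, uniformly in $\eps$.

By the Gaussian bound and \cite{SW}, the imaginary powers of $H+\eps$ and $-\Delta+\eps$ are bounded on $L^{p_0}$ for $1<p_0<\infty$. Their norms grow polynomially and are uniform in $\eps$. Stein interpolation now shows that $e^{\eps\Delta}(-\Delta+\eps)^{s/2}(H+\eps)^{-s/2}$ is uniformly bounded on $L^p$ whenever $\frac sd<\frac1p<1$. Apply this operator to $H^{s/2}u$ with $u\in H^1$ and let $\eps\to0$. As $H$ has trivial kernel, we obtain
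$$
\|(-\Delta)^{\frac s2}u\|_{L^p}\lesssim\|H^{\frac s2}u\|_{L^p} .
$$
On the other hand, $0\leq H\leq-C\Delta$, so operator monotonicity gives $\|H^{s/2}f\|\lesssim\|(-\Delta)^{s/2}f\|$. The corollary follows by applying \eqref{hom} to $H^{s/2}f$.
\end{proof}

\end{document}
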